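\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsthm}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tZ}{\widetilde{\mathcal{Z}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[On the figure-eight conjecture]{On the figure-eight conjecture and multiple zeta values along an arbitrary loop}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hirose and Sato conjectured that the iterated integrals of weight $w$
on the figure-eight loop in $\mathbb{P}^{1}\setminus\{0,1,\infty\}$ span
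\[
(2\pi i)^{3}\cZ_{w-3}+(2\pi i)^{4}\cZ_{w-4},
\]
where $\cZ_{w}$ is the space of multiple zeta values of weight $w$.
We prove this conjecture and find all loops with the same property.
We also show that every non-peripheral loop gives all multiple zeta
values linearly over $\Q[2\pi i]$, up to a fixed power of $2\pi i$.
As further consequences, multitangent functions are spanned by those
with no entry $1$, and finite and symmetric multiple zeta values are
spanned by those with entries $1$ and $2$.
\end{abstract}
\maketitle

\section{Introduction}

For an index $\kk=(k_{1},\ldots,k_{d})$ with $k_{d}\geq2$, the
multiple zeta value (MZV) of weight $|\kk|=k_{1}+\cdots+k_{d}$ is
\[
\zeta(\kk)=\sum_{0<n_{1}<\cdots<n_{d}}\frac{1}{n_{1}^{k_{1}}\cdots n_{d}^{k_{d}}}.
\]
Let $\cZ_{w}$ be the $\Q$-span of the MZVs of weight $w$, where
$\cZ_{0}=\Q$ and $\cZ_{w}=0$ for $w<0$. Throughout the paper we put
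\[
t=2\pi i,\qquad\tZ_{w}=\cZ_{w}+t\cZ_{w-1}=\sum_{j\geq0}t^{j}\cZ_{w-j}.
\]

In 2017, Hirose and Sato \cite{HS1} proved Hoffman's identity for
$\zeta(3,\{2\}^{n},1,2)$, and they later extended it to the block
shuffle identities \cite{HS2}. Their recent sandwiched cyclic sum
formula \cite{HS3} recovers a family of these identities and holds
for paths with self-intersections. Each crossing contributes an integral
of the following kind. For a loop $\ell$ in $\mathbb{C}\setminus\{0,1\}$
based at $z_{0}$ and a nonempty word $B=e_{b_{1}}\cdots e_{b_{w}}$
in $e_{0},e_{1}$, put
\[
J_{\ell}(B)=\sum_{j=0}^{w-1}I_{\ell}(z_{0};b_{j+1},\ldots,b_{w},b_{1},\ldots,b_{j};z_{0}),
\]
where $I_{\ell}$ is the iterated integral of the forms $dz/(z-b)$
along $\ell$. This number depends only on the free homotopy class
of $\ell$. Let $\cS_{w}(\ell)$ be the $\Q$-span of the $J_{\ell}(B)$
with $B$ of length $w$. For the figure-eight loop $\ell_{8}$, which
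turns clockwise about $0$ and counterclockwise about $1$, Hirose
and Sato conjectured \cite[Remark 3.2]{HS3} that
\[
\cS_{w}(\ell_{8})=t^{3}\tZ_{w-3}\qquad(w\geq3).
\]
(They leave out the word $e_{0}^{w}$, which does not affect the span.)

The closest earlier result is Yasuda's theorem \cite{Ya} that the
symmetric MZVs, which come from a based loop, span all MZVs modulo
$\pi^{2}$; see also Seki \cite{Se} on Zhao's conjectural basis. The
span of the symmetric MZVs is closed under multiplication, so generating
the algebra of MZVs and spanning it are the same problem there. This
is not so for a free loop, since a product of two elements of $t^{3}\tZ$
is divisible by $t^{6}$. We shall instead prove a linear independence
statement for the action of the motivic Lie algebra.

A loop is called \emph{peripheral} if it is freely homotopic to a
power, possibly trivial, of a small circle about $0$, $1$ or $\infty$.
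Our main theorem treats all loops.

\begin{thm}
\label{thm:main}Let $\ell$ be a loop with winding numbers $m$ and
$n$ about $0$ and $1$.
\begin{enumerate}
\item The equality $\cS_{w}(\ell)=t^{3}\tZ_{w-3}$ holds for all $w\geq3$
if and only if $mn(n-m)\neq0$.
\item There is an integer $\nu\geq3$, independent of $w$, such that
\[
t^{\nu}\tZ_{w-\nu}\subset\sum_{0\leq j<w}t^{j}\cS_{w-j}(\ell)\qquad(w\geq\nu)
\]
if and only if $\ell$ is not peripheral.
\end{enumerate}
\end{thm}

The case $(m,n)=(-1,1)$ of (1) gives the figure-eight conjecture.
The sum in (2) is simply $\cS_{w}(\ell)$ unless $m=n=0$. We do not
determine the smallest $\nu$ when $mn(n-m)=0$.

The main step can be stated in terms of the multitangent functions
\[
\Psi_{\kk}(s)=\sum_{-\infty<n_{1}<\cdots<n_{d}<\infty}\frac{1}{(s+n_{1})^{k_{1}}\cdots(s+n_{d})^{k_{d}}}\qquad(k_{1},k_{d}\geq2).
\]
Let $\eta(\kk)\in\cZ_{|\kk|-2}$ be the coefficient of $s^{-2}$ in
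the Laurent expansion of $\Psi_{\kk}$ at $s=0$.

\begin{thm}
\label{thm:eta}For $N\geq0$, the numbers $\eta(\kk)$ with $|\kk|=N+2$
and $k_{1},\ldots,k_{d}\geq2$ span $\cZ_{N}/\pi^{2}\cZ_{N-2}$.
\end{thm}

This theorem has two more consequences. Bouillot \cite{Bo} conjectured
that the entry $1$ can be eliminated from multitangent functions.
The first corollary proves this. It also refines the theorem of Hirose
\cite{H1} that the span of all multitangent functions is a module
over the MZVs.

\begin{cor}
\label{cor:multitangent}For $w\geq2$, the functions $\Psi_{\kk}$
with $|\kk|=w$ and $k_{1},\ldots,k_{d}\geq2$ span $\sum_{j\geq2}\cZ_{w-j}\Psi_{j}$
over $\Q$. In particular, they span all multitangent functions of
weight $w$.
\end{cor}

\begin{cor}
\label{cor:finite}The symmetric MZVs of weight $N$ with entries
in $\{1,2\}$ span $\cZ_{N}/\pi^{2}\cZ_{N-2}$. The finite MZVs of
weight $N$ with entries in $\{1,2\}$ span all finite MZVs of weight
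$N$.
\end{cor}

The proof of Theorem \ref{thm:eta} builds on two earlier ideas. One
is Brown's use of the level filtration and of the $2$-adic properties
of Zagier's formula \cite{Br,Za}. The other is Willwacher's description
\cite{Wi} of the Grothendieck--Teichm\"uller Lie algebra in characteristic
$2$, which arose from the proof of the Deligne--Drinfeld conjecture
\cite{OAI} (see also \cite{H2}). The independence that we need fails
modulo $2$, and we obtain it by working modulo $4$.

Section \ref{sec:review} collects the results that we quote. Theorem
\ref{thm:eta} and its corollaries are proved in Section \ref{sec:eta}.
We prove Theorem \ref{thm:main} (1) in Section \ref{sec:eight}, and
deduce (2) in Section \ref{sec:general} by means of Katz's convolution.

\section{A review of the motivic Lie algebra\label{sec:review}}

Put $x=e_{0}$ and $y=-e_{1}$, and write $\langle F,v\rangle$ for the
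coefficient of a word $v$ in a series $F$. Let $\Phi$ be the generating
series of the shuffle regularized iterated integrals from $0$ to $1$,
so that $\langle\Phi,yx^{k_{1}-1}\cdots yx^{k_{d}-1}\rangle=\zeta(\kk)$.
For a polynomial $\psi$ in $x,y$, define a derivation $D_{\psi}$ by
\[
D_{\psi}(x)=[\psi,x],\qquad D_{\psi}(y)=0.
\]
The Ihara bracket satisfies $D_{\{\psi,\varphi\}}=[D_{\psi},D_{\varphi}]$.

We use the following facts from \cite{DG,Br}. Let $\mathcal{A}=\bigoplus_{N}\mathcal{A}_{N}$
be the Hopf algebra of motivic MZVs modulo $\zeta^{\mathfrak{m}}(2)$,
and let $\Phi^{\mathfrak{a}}$ be the version of $\Phi$ with coefficients
in $\mathcal{A}$. The period map sends $\mathcal{A}_{N}$ onto $\cZ_{N}/\pi^{2}\cZ_{N-2}$.
The graded dual of $\mathcal{A}$ is the enveloping algebra of the
motivic Lie algebra $\g$, which is free on one generator in each odd
weight $\geq3$. Evaluation on $\Phi^{\mathfrak{a}}$ identifies $\g$
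with a space of Lie polynomials in $x,y$ closed under the Ihara bracket.
The substitution
\[
\theta:\ x\mapsto(\Phi^{\mathfrak{a}})^{-1}x\Phi^{\mathfrak{a}},\quad y\mapsto y
\]
is the coaction of $\mathcal{A}$ on the fundamental group based at
$1$. Thus, if we apply a product of elements $\psi_{1},\ldots,\psi_{r}\in\g$
to the coefficients of $\theta$, we get $\pm D_{\psi_{1}}\cdots D_{\psi_{r}}$.
(Some conventions reverse the order of the factors, which does not
matter below.) Finally, $\g$ lies in $\mathfrak{grt}_{1}$ when written
in $e_{0},e_{1}$, and hence in the double shuffle Lie algebra $\mathfrak{dmr}_{0}$
when written in $x,y$ \cite{Fu}.

\begin{prop}[{\cite[Theorem 1.3]{Wi}}]
\label{prop:W}The Lie algebra $\mathfrak{grt}_{1}(\F_{2})$ is freely
generated by the elements
\[
\bar{\sigma}_{3}=[x+y,[x,y]],\qquad\bar{\sigma}_{2k+3}=\{[x,y],\bar{\sigma}_{2k+1}\}\quad(k\geq1).
\]
\end{prop}

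Put $R=\mathbb{Z}_{(2)}$. The reduction of $\g\cap R\langle x,y\rangle$
modulo $2$ embeds in $\mathfrak{grt}_{1}(\F_{2})$, and the two have
the same dimension in each weight. We can therefore choose homogeneous
lifts $\sigma_{2k+1}\in\g\cap R\langle x,y\rangle$ of the $\bar{\sigma}_{2k+1}$,
and these freely generate $\g$.

The elements $y_{j}=x^{j-1}y$ ($j\geq1$) freely generate a subalgebra
$W$ of $\Q\langle x,y\rangle$. It has the harmonic coproduct $\Delta(y_{j})=\sum_{i=0}^{j}y_{i}\otimes y_{j-i}$,
where $y_{0}=1$. Every $D_{\psi}$ preserves $W$ and kills $y_{1}$.

\begin{prop}[{\cite[Proposition 4.3.1]{Ra}; see also \cite{EF}}]
\label{prop:Ra}Let $\psi\in\mathfrak{dmr}_{0}$ have weight $w$.
There is $\psi'\in\psi+\Q y^{w}$ with the following properties. The
element $\psi_{*}\in W$ obtained from $\psi'$ by discarding the words
that end in $x$ is primitive, and $v\mapsto D_{\psi'}(v)+v\psi_{*}$
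is a coderivation of $W$.
\end{prop}

We shall work in the Hopf algebra
\[
Y=R\langle y_{1},y_{2},\ldots\rangle/(y_{1})=R\langle y_{2},y_{3},\ldots\rangle,
\]
in which a word vanishes if it begins with $y$ or contains $yy$.
Let $D_{k}$ be the derivation of $Y$ induced by $D_{\sigma_{2k+1}}$.
We set
\[
a=y_{2},\qquad b=y_{3},\qquad b_{j}=(\ad a)^{j}b\quad(j\geq0).
\]
These elements are primitive in $Y$.

\begin{lem}
\label{lem:mod2}Each $D_{k}$ is a coderivation of $Y$, and $D_{k}\equiv\ad b_{k-1}\pmod2$.
\end{lem}

\begin{proof}
Right multiplication by a primitive element is a coderivation, and
$D_{y^{w}}=\ad(y_{1}^{w})$ vanishes on $Y$. So the first claim follows
from Proposition \ref{prop:Ra}. Modulo $2$, we have $[x,y]=xy+yx$
and $\bar{\sigma}_{3}=x^{2}y+yx^{2}+xy^{2}+y^{2}x$. The formula
\begin{equation}
D_{\psi}(y_{j})=\psi x^{j-1}y-x^{j-1}\psi y\label{eq:Dy}
\end{equation}
then shows that $D_{[x,y]}=\ad a$ and $D_{\bar{\sigma}_{3}}=\ad b$ on
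$Y/2Y$. The second claim follows from the recursion in Proposition
\ref{prop:W}.
\end{proof}

The fact that the action becomes inner modulo $2$ appears in \cite[Section 4.2]{Wi},
with the roles of $x$ and $y$ exchanged.

\section{A proof of Theorem \ref{thm:eta}\label{sec:eta}}

Most of this section is devoted to the following proposition.

\begin{prop}
\label{prop:free}The elements $D_{k_{1}}\cdots D_{k_{r}}(a)$, where
$r\geq0$ and $k_{1},\ldots,k_{r}\geq1$, are linearly independent in
$Y\otimes\Q$.
\end{prop}

Let $H=R\langle a,b\rangle$, which is a Hopf subalgebra of $Y$. We
call the degree in $b$ the \emph{level}. Elements of levels one and
two will be written as commutative polynomials by the rules
\[
a^{i}ba^{j}\leftrightarrow p^{i}q^{j},\qquad a^{i}ba^{j}ba^{l}\leftrightarrow p^{i}q^{j}r^{l}.
\]
Let $\pr:Y\to H$ be the algebra homomorphism that fixes $a,b$ and
kills $y_{4},y_{5},\ldots$. By (\ref{eq:Dy}), $D_{k}$ preserves the
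kernel of $\pr$, and so it induces a derivation of $H$. This derivation
preserves the ideal generated by $b$, again by (\ref{eq:Dy}), and it
changes the parity of the level because its weight is odd. Hence it
raises the level by at least one. Let $D_{k}^{(1)}$ be its component
that raises the level by exactly one.

\begin{lem}
\label{lem:mod4}After multiplying each $\sigma_{2k+1}$ by a unit
of $R$, we have
\[
D_{k}^{(1)}\equiv\ad\bigl((p+q)^{k-1}\bigr)\pmod4.
\]
\end{lem}

\begin{proof}
Write $\sigma=\sigma_{2k+1}$ and put
\[
c=\langle\sigma,yx^{2k}\rangle,\qquad c'=\langle\sigma,(xy)^{k}x\rangle,\qquad Z(p,q)=\sum_{i+j=k-1}\langle\sigma,a^{i}ba^{j}\rangle p^{i}q^{j}.
\]
A Lie polynomial of odd weight is invariant under reversal of words.
Thus (\ref{eq:Dy}) gives
\begin{equation}
D_{k}^{(1)}(b)=Zb-bZ',\qquad D_{k}^{(1)}(a)=Za-aZ'+c'(a^{k}b-ba^{k}),\label{eq:D1}
\end{equation}
where $Z'=Z(q,p)$. Since $\sigma$ vanishes on the shuffle product
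of $x$ and $(xy)^{k}$, we have $c'=-2Z(1,1)$.

If $k=1$, then $Z=c$ and $D_{1}^{(1)}=\mu\ad b$ with $\mu=3c$. Let
$k\geq2$. The motivic form of Zagier's formula \cite[Theorem 4.3]{Br}
states that
\[
\langle\sigma,a^{i}ba^{j}\rangle=2(-1)^{k}c\left(\binom{2k}{2j+2}-(1-2^{-2k})\binom{2k}{2i+1}\right).
\]
The case $i=0$ shows that $\mu=(-1)^{k}2^{2-2k}kc$ lies in $R$. As
$k<2^{2k-2}$, it follows that $c$ is even. Therefore, modulo $4$,
\begin{align*}
Z & \equiv\frac{\mu}{2k}\sum_{i+j=k-1}\binom{2k}{2i+1}p^{i}q^{j}=\mu\,\frac{(p+q+2\sqrt{pq})^{k}-(p+q-2\sqrt{pq})^{k}}{4k\sqrt{pq}}\\
 & =\mu\sum_{0\leq2j<k}\binom{k-1}{2j}\frac{(4pq)^{j}}{2j+1}(p+q)^{k-1-2j}\equiv\mu(p+q)^{k-1}.
\end{align*}
In particular, $Z'\equiv Z$ and $c'\equiv0\pmod4$.

By (\ref{eq:D1}), we now have $D_{k}^{(1)}\equiv\mu\ad((p+q)^{k-1})\pmod4$
for every $k\geq1$. Lemma \ref{lem:mod2} shows that $\mu$ is a unit,
and we divide $\sigma$ by $\mu$.
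\end{proof}

We keep this normalization, which does not alter the reduction of
$\sigma_{2k+1}$. By Lemma \ref{lem:mod2}, the equation
\begin{equation}
[D_{k},\ad a]=D_{k+1}+2E_{k}\label{eq:E}
\end{equation}
defines an operator $E_{k}$ on $Y$ which is both a derivation and a
coderivation. It induces a derivation of $H$ that raises the level
by at least one. Since
\[
(q-p)(p+q)^{k-1}-(p+q)^{k}=-2p(p+q)^{k-1},
\]
Lemma \ref{lem:mod4} shows that its component of level one is
\begin{equation}
E_{k}^{(1)}\equiv\ad(ab_{k-1})\pmod2.\label{eq:E1}
\end{equation}

Put $\overline{Y}=Y/2Y$ and $\overline{H}=H/2H$. The elements $b_{0},b_{1},\ldots$
freely generate a subalgebra $U$ of $\overline{H}$, and $\overline{H}=\bigoplus_{i\geq0}Ua^{i}$.
We let $U$ act on $\overline{Y}$ by $b_{j}*v=[b_{j},v]$. This action
preserves $\overline{H}$ and the space of primitive elements. For
$k,l\geq1$, the element
\[
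v_{l,k}=E_{k}(b_{l-1})\in\overline{Y}
\]
is primitive because $E_{k}$ is a coderivation.

\begin{lem}
\label{lem:basis}The classes of the $v_{l,k}$ in $\overline{Y}/\overline{H}$
are linearly independent over $U$.
\end{lem}

\begin{proof}
We first show that $\overline{Y}/\overline{H}$ is a free $U$-module.
It is the direct sum of the submodules $\overline{H}v\overline{H}$,
where $v$ runs over the nonempty words whose first and last letters
belong to $\{y_{4},y_{5},\ldots\}$. Each of them is isomorphic to
$\overline{H}\otimes\overline{H}$ with the action
\[
b_{j}*(f\otimes g)=b_{j}f\otimes g+f\otimes gb_{j}.
\]
Filtering by the weight of $g$ removes the second term. Hence the elements
$a^{i}\otimes g$, with $g$ a word in $a,b$, form a basis over $U$.

Let $M$ be the submodule generated by the classes of the $v_{l,k}$.
Since $U$ is a free algebra, a graded submodule of a free graded $U$-module
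is free. So $M$ is free, and any minimal homogeneous set of generators
of $M$ is a basis. It remains to prove that our generators are minimal.
Suppose that
\[
h=\sum_{l,k}(c_{l,k}+u_{l,k})*v_{l,k}\in\overline{H},
\]
where $c_{l,k}\in\F_{2}$ and the $u_{l,k}\in U$ have no constant term.
We must show that all $c_{l,k}$ vanish.

The element $h$ is primitive, and hence so is its component $f$ of
level two. Since $h=\pr(h)$, the congruence (\ref{eq:E1}) gives
\[
f=\sum_{l,k}c_{l,k}[ab_{k-1},b_{l-1}].
\]
Put $P=p+q$, $Q=q+r$ and $C(P,Q)=\sum c_{l,k}P^{l-1}Q^{k-1}$. In
polynomial notation,
\[
f=p\,C(Q,P)+q\,C(P,Q)=p\bigl(C(P,Q)+C(Q,P)\bigr)+P\,C(P,Q).
\]
A primitive element of positive level is unchanged when a central
indeterminate is added to $a$. This substitution translates $p$ and
fixes $P$ and $Q$, so $C(P,Q)=C(Q,P)$ and $f=PC$. A primitive element
is also fixed by the antipode in characteristic $2$. The antipode of
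$\overline{H}$ reverses words, and so it exchanges $P$ and $Q$. Thus
$PC=QC$, which gives $C=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:free}]
Let $s_{k}$ ($k\geq1$) be non-commuting variables of weight $2k+1$.
If the proposition is false, there is a homogeneous $u\in R\langle s_{1},s_{2},\ldots\rangle$
of positive weight, not divisible by $2$, such that $u(D_{1},D_{2},\ldots)(a)=0$.
Apply $\pr$ and take the component of level one. Since $D_{k}^{(1)}(a)\neq0$,
we find that $u$ has no linear term. Hence we can write
\[
u=\sum_{l,k}u_{l,k}s_{l}s_{k}.
\]

For a derivation $\delta$ of $Y$, put $u*\delta=u(\ad D_{1},\ad D_{2},\ldots)(\delta)$.
Since $[D_{k},\ad v]=\ad(D_{k}v)$, we have $u*\ad a=0$. By (\ref{eq:E}),
this means that
\begin{equation}
L(D_{1},D_{2},\ldots)+2\sum_{l,k}u_{l,k}*[D_{l},E_{k}]=0,\label{eq:L}
\end{equation}
where $L$ is the Lie polynomial $\sum_{l,k}u_{l,k}(\ad s_{1},\ad s_{2},\ldots)([s_{l},s_{k+1}])$.

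Reduce (\ref{eq:L}) modulo $2$. By Lemma \ref{lem:mod2}, $L(b_{0},b_{1},\ldots)$
is central in $\overline{Y}$, and so it is zero. As the $b_{j}$ generate
a free algebra, $L=2L'$ for a Lie polynomial $L'$ over $R$. Now divide
(\ref{eq:L}) by $2$ and reduce modulo $2$ again. Since $[D_{l},E_{k}]\equiv\ad v_{l,k}$,
the element
\[
L'(b_{0},b_{1},\ldots)+\sum_{l,k}u_{l,k}(b_{0},b_{1},\ldots)*v_{l,k}
\]
is central in $\overline{Y}$, and so it is zero as well. Its first
term lies in $\overline{H}$. By Lemma \ref{lem:basis}, every $u_{l,k}$
is divisible by $2$, which contradicts the choice of $u$.
\end{proof}

The next lemma is a form of the relation between multitangent functions
and symmetric MZVs found in \cite{H1}. We include its short proof.

\begin{lem}
\label{lem:eta}If $k_{1},\ldots,k_{d}\geq2$, then $\eta(\kk)=\langle\Phi^{-1}x\Phi,\,x^{k_{1}-1}yx^{k_{2}-1}\cdots yx^{k_{d}-1}\rangle$.
\end{lem}

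\begin{proof}
The regularized integral of $x^{j}$ from $0$ to $z$ is $(\log z)^{j}/j!$.
Termwise integration therefore gives
\[
\sum_{j\geq0}\langle\Phi,x^{j}yx^{k_{i+1}-1}\cdots yx^{k_{d}-1}\rangle s^{j}=\sum_{0<n_{i+1}<\cdots<n_{d}}\prod_{l>i}(s+n_{l})^{-k_{l}}.
\]
Since $\Phi^{-1}$ is the antipode of $\Phi$, we also have
\[
\sum_{j\geq0}\langle\Phi^{-1},x^{k_{1}-1}y\cdots x^{k_{i-1}-1}yx^{j}\rangle s^{j}=\sum_{n_{1}<\cdots<n_{i-1}<0}\prod_{l<i}(s+n_{l})^{-k_{l}}.
\]
Consider the coefficient of $s^{k_{i}-2}$ in the product of these
two series. It is the contribution to $\eta(\kk)$ of the terms with
$n_{i}=0$. It is also the contribution to the right-hand side of the
terms in which the middle letter of $\Phi^{-1}x\Phi$ falls in the
factor $x^{k_{i}-1}$. Summing over $i$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eta}]
By Lemma \ref{lem:eta}, the image of $\theta(a)$ modulo $y_{1}$ is
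\[
\sum_{k_{1},\ldots,k_{d}\geq2}\eta^{\mathfrak{a}}(\kk)\,y_{k_{1}}\cdots y_{k_{d}},
\]
where $\eta^{\mathfrak{a}}(\kk)\in\mathcal{A}_{|\kk|-2}$ has period
$\eta(\kk)$. The monomials of weight $N$ in the $\sigma_{2k+1}$ form
a basis of the dual of $\mathcal{A}_{N}$. Applied to the coefficients
of this series, they give the elements $\pm D_{j_{1}}\cdots D_{j_{r}}(a)$.
By Proposition \ref{prop:free}, no nonzero linear form on $\mathcal{A}_{N}$
kills all the $\eta^{\mathfrak{a}}(\kk)$. Hence they span $\mathcal{A}_{N}$,
and the period map gives the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:multitangent}]
Let $\mathcal{T}_{w}$ be the span in question. By Bouillot's reduction
theorem \cite{Bo}, every multitangent function $\Psi_{\kk}$ of weight
$w$ lies in $\sum_{j\geq2}\cZ_{w-j}\Psi_{j}$. The coefficient of $\Psi_{2}$
is $\eta(\kk)$, as one sees from the polar parts at $0$.

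We prove the opposite inclusion by induction, the case $w=2$ being
clear. The space $\mathcal{T}_{w}$ contains the derivatives of the
elements of $\mathcal{T}_{w-1}$, and hence it contains $\cZ_{w-j}\Psi_{j}$
for $j\geq3$. By the harmonic product it also contains $\Psi_{2}\mathcal{T}_{w-2}$.
Since $\Psi_{2}^{2}=\Psi_{4}+4\zeta(2)\Psi_{2}$, it contains $\pi^{2}\cZ_{w-4}\Psi_{2}$.
Theorem \ref{thm:eta} now shows that it contains $\cZ_{w-2}\Psi_{2}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:finite}]
The motivic symmetric MZV of an index $(l_{1},\ldots,l_{r})$ is
\[
\langle\Phi^{\mathfrak{a}}y(\Phi^{\mathfrak{a}})^{-1},\,yx^{l_{1}-1}\cdots yx^{l_{r}-1}y\rangle.
\]
By duality, exchanging $e_{0}$ and $e_{1}$ sends $\Phi^{\mathfrak{a}}$
to its inverse. The word in Lemma \ref{lem:eta} has no factor $yy$,
so its image has no factor $xx$. Thus each $\eta^{\mathfrak{a}}(\kk)$
with all $k_{i}\geq2$ is, up to sign, a motivic symmetric MZV with
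entries in $\{1,2\}$, and these span $\mathcal{A}_{N}$. The period
map gives the first claim. For the second, apply the homomorphism
$\mathcal{A}\to\prod_{p}\F_{p}/\bigoplus_{p}\F_{p}$ that sends each
motivic symmetric MZV to the finite MZV of the same index. Its existence
follows from work of Akagi--Hirose--Yasuda and Jarossay; see \cite{Ro}.
\end{proof}

\section{A proof of the figure-eight conjecture\label{sec:eight}}

Let $\Gamma$ be the fundamental group of $\mathbb{C}\setminus\{0,1\}$
at the usual tangential base point at $1$. It is free on the positive
loops $\gamma_{0}$ and $\gamma_{1}$ about $0$ and $1$. For $g\in\Gamma$
with winding numbers $m_{g}$ and $n_{g}$, we set
\[
\kappa(g)=m_{g}n_{g}(n_{g}-m_{g}).
\]
We extend $\kappa(g)$ and $J_{g}$ linearly to $\xi\in\Q[\Gamma]$, and
let $\cS_{w}(\xi)$ be the span of the $J_{\xi}(B)$ with $B$ of length
$w$.

\begin{prop}
\label{prop:xi}Let $\xi\in\Q[\Gamma]$. If $\kappa(\xi)\neq0$, then
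\[
\sum_{j=0}^{w-3}t^{j}\cS_{w-j}(\xi)=t^{3}\tZ_{w-3}\qquad(w\geq3).
\]
If $\kappa(\xi)=0$, then $\cS_{w}(\xi)\subset t^{4}\tZ_{w-4}$ for $w\geq4$.
\end{prop}

\begin{proof}
For a series $F$ in $e_{0},e_{1}$ and a word $B$ of length $w$, let
$F^{\circ}(B)$ be the sum of the coefficients in $F$ of the $w$ rotations
of $B$. Then $(FG)^{\circ}=(GF)^{\circ}$. Let $T(g)$ be the generating
series of the iterated integrals along $g$, so that $J_{g}=T(g)^{\circ}$.
The map $T$ is multiplicative, and
\[
T(\gamma_{0})=\exp(te_{0}'),\qquad T(\gamma_{1})=\exp(te_{1}),\qquad e_{0}'=\Phi^{-1}e_{0}\Phi.
\]
Hence $T(g)=\sum_{j}t^{j}T_{j}(e_{0}',e_{1})$, where $T_{j}$ is a
non-commutative polynomial over $\Q$, homogeneous of degree $j$. Its
commutative image is $(me_{0}'+ne_{1})^{j}/j!$, where $(m,n)=(m_{g},n_{g})$,
and $T_{j}(e_{0}',e_{1})^{\circ}(B)$ lies in $\cZ_{w-j}$. In degree
at most three, two monomials in two letters with the same commutative
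image are rotations of each other. Moreover, $((e_{0}')^{j})^{\circ}=(e_{0}^{j})^{\circ}$.

For $w=3$, these remarks and $\cZ_{1}=0$ give $\cS_{3}(\xi)\subset\Q t^{3}$
and
\[
J_{\xi}(e_{0}e_{1}^{2})-J_{\xi}(e_{0}^{2}e_{1})=\tfrac{1}{2}\kappa(\xi)t^{3}.
\]
This proves the case $w=3$.

Let $w\geq4$ and put $C_{ij}=((e_{0}')^{i}e_{1}^{j})^{\circ}(B)$. Modulo
$t^{4}\tZ_{w-4}$, we get
\[
J_{g}(B)\equiv t^{2}mn\,C_{11}+\tfrac{1}{2}t^{3}mn\,(mC_{21}+nC_{12}).
\]
For a large circle with either orientation, we have $m=n=\pm1$ and
$J_{g}(B)=(\pm t)^{w}/(w-1)!\equiv0$. It follows that $t^{2}C_{11}\equiv0$
and $t^{3}(C_{21}+C_{12})\equiv0$. Therefore
\begin{equation}
J_{\xi}(B)\equiv\tfrac{1}{2}\kappa(\xi)\,t^{3}\,(e_{0}'e_{1}^{2})^{\circ}(B)\pmod{t^{4}\tZ_{w-4}}.\label{eq:J}
\end{equation}
This proves the claim for $\kappa(\xi)=0$, and shows that $\cS_{w}(\xi)\subset t^{3}\tZ_{w-3}$
in all cases.

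Now take $B=e_{0}^{k_{1}-1}e_{1}\cdots e_{1}e_{0}^{k_{d}-1}e_{1}^{2}$ with
$k_{1},\ldots,k_{d}\geq2$ and $|\kk|=w-1$. Exactly one rotation of
$B$ ends in $e_{1}^{2}$. By Lemma \ref{lem:eta},
\[
(e_{0}'e_{1}^{2})^{\circ}(B)=(-1)^{d-1}\eta(\kk).
\]
If $\kappa(\xi)\neq0$, then (\ref{eq:J}) and Theorem \ref{thm:eta}
give $\cS_{w}(\xi)+t^{4}\tZ_{w-4}=t^{3}\tZ_{w-3}$. The proposition follows
by induction on $w$.
\end{proof}

For example, $\kappa(\ell_{8})=-2$ and $\eta(2,3)=3\zeta(3)$, so $J_{\ell_{8}}(e_{0}e_{1}e_{0}^{2}e_{1}^{2})\equiv3t^{3}\zeta(3)$
modulo $\Q t^{6}$. This agrees with \cite[Example 3.1]{HS3}.

\begin{proof}[Proof of Theorem \ref{thm:main} (1)]
By the shuffle product, $tm\,J_{\ell}(B)$ is the sum of the values
of $J_{\ell}$ on the words obtained by inserting $e_{0}$ after one
letter of $B$. The same holds for $tn\,J_{\ell}(B)$ with $e_{1}$. Hence
$t\cS_{w}(\ell)\subset\cS_{w+1}(\ell)$ unless $m=n=0$. If $mn(n-m)\neq0$,
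Proposition \ref{prop:xi} therefore gives $\cS_{w}(\ell)=t^{3}\tZ_{w-3}$.
Otherwise it gives $\cS_{6}(\ell)\subset\Q t^{6}\subset\mathbb{R}$, and
so $t^{3}\zeta(3)\notin\cS_{6}(\ell)$.
\end{proof}

\section{A proof for an arbitrary loop\label{sec:general}}

To prove Theorem \ref{thm:main} (2), we pass from a given loop to a
linear combination of loops on which $\kappa$ does not vanish. We use
two operations, of which the first is taking powers.

\begin{lem}
\label{lem:power}For $g\in\Gamma$ and $r\geq1$, we have $\cS_{w}(g^{r})\subset\cS_{w}(g)$.
\end{lem}

\begin{proof}
By the Poincar\'e--Birkhoff--Witt theorem, $\Q\langle e_{0},e_{1}\rangle$
is the direct sum of the symmetric powers of the free Lie algebra. Let
$\varphi_{r}$ be the linear map that multiplies the $j$-th summand by
$r^{j}$. Since $T(g)$ is the exponential of a Lie series, $T(g^{r})=\varphi_{r}(T(g))$.
The map $\varphi_{r}$ preserves length and commutes with $\ad e_{0}$
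and $\ad e_{1}$. In positive length, the images of these two operators
span the kernel of $F\mapsto F^{\circ}$. Hence $T(g^{r})^{\circ}$ is
obtained from $T(g)^{\circ}$ by a rational linear map that preserves
length.
\end{proof}

The second operation is Katz's convolution \cite{Ka}. For square matrices
$A_{0},A_{1}$ of the same size, let $\tau_{g}(A_{0},A_{1})$ be the trace
of the monodromy along $g$ of the system
\[
dF=F\left(A_{0}\frac{dz}{z}+A_{1}\frac{dz}{z-1}\right).
\]
It is an entire function of the entries, with the expansion
\begin{equation}
\tau_{g}(A_{0},A_{1})=\tr1+\sum_{w\geq1}\frac{1}{w}\sum_{B\in\{e_{0},e_{1}\}^{w}}J_{g}(B)\tr B(A_{0},A_{1}).\label{eq:tau}
\end{equation}
For a scalar $\lambda$, put
\[
\mathrm{C}_{\lambda}(A_{0},A_{1})=\left(\begin{pmatrix}A_{0}+\lambda & 0\\
A_{1} & 0
\end{pmatrix},\begin{pmatrix}0 & A_{0}\\
0 & A_{1}+\lambda
\end{pmatrix}\right).
\]
These are the transposes of the matrices in \cite{DR}, because our
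solutions are row vectors.

\begin{prop}[\cite{DR}]
\label{prop:DR}For every $g\in\Gamma$, there are Laurent polynomials
$c_{g,h}$ ($h\in\Gamma$) with integer coefficients, almost all zero,
such that
\[
\tau_{g}(\mathrm{C}_{\lambda}(A_{0},A_{1}))=\sum_{h\in\Gamma}c_{g,h}(e^{t\lambda})\,\tau_{h}(A_{0},A_{1})
\]
for all $\lambda$ and all $A_{0},A_{1}$ of any size.
\end{prop}

Indeed, for generic $(A_{0},A_{1},\lambda)$, \cite[Theorem 4.7]{DR} identifies
the monodromy of $\mathrm{C}_{\lambda}(A_{0},A_{1})$ with the multiplicative
convolution of the monodromy of $(A_{0},A_{1})$. The latter is given
by a fixed homomorphism $\Gamma\to GL_{2}(\mathbb{Z}[\Lambda^{\pm1}][\Gamma])$
evaluated at $\Lambda=e^{t\lambda}$. Taking traces gives the identity
for generic parameters, and continuity gives it for all.

Adding scalars $\alpha$ and $\beta$ to $A_{0}$ and $A_{1}$, we obtain
\begin{equation}
\tau_{g}(\mathrm{C}_{\lambda}(A_{0}+\alpha,A_{1}+\beta))=\sum_{h}c_{g,h}(e^{t\lambda})\,e^{t(m_{h}\alpha+n_{h}\beta)}\,\tau_{h}(A_{0},A_{1}).\label{eq:twist}
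\end{equation}
Let $G_{g}(\alpha,\beta,\lambda)=\tau_{g}(\mathrm{C}_{\lambda}(\alpha,\beta))$,
the trace for a hypergeometric system of rank two, and put $K=\partial_{\alpha}\partial_{\beta}(\partial_{\beta}-\partial_{\alpha})$.
Taking $A_{0}=A_{1}=0$ of size one in (\ref{eq:twist}), we find
\begin{equation}
KG_{g}=t^{3}\sum_{h}c_{g,h}(e^{t\lambda})\,e^{t(m_{h}\alpha+n_{h}\beta)}\,\kappa(h).\label{eq:K}
\end{equation}

\begin{lem}
\label{lem:peripheral}If $KG_{g^{r}}=0$ for all $r\geq1$, then $g$
is peripheral.
\end{lem}

\begin{proof}
Let $M(\alpha,\beta,\lambda)$ be the monodromy of $\mathrm{C}_{\lambda}(\alpha,\beta)$
along $g$. Its characteristic polynomial has entire coefficients. Choose
a polydisc on which its eigenvalues are $e^{f}$ and $e^{f'}$, with
$f$ and $f'$ holomorphic, and on which they are either everywhere
distinct or identically equal. Then $G_{g^{r}}=e^{rf}+e^{rf'}$. The
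function $e^{-rf}Ke^{rf}$ is a polynomial in $r$ whose coefficient of
$r^{3}$ is
\[
\partial_{\alpha}f\cdot\partial_{\beta}f\cdot(\partial_{\beta}f-\partial_{\alpha}f).
\]
The sequences $(r^{j}\mu^{r})_{r\geq1}$ are linearly independent for
distinct pairs $(j,\mu)$ with $\mu\neq0$. So this product vanishes,
and one of its three factors vanishes identically. Thus $f$ depends
only on $(\beta,\lambda)$, only on $(\alpha,\lambda)$, or only on $(\alpha+\beta,\lambda)$.

In each case, $f$ is constant along a family of parallel complex lines.
By analytic continuation, the constant $e^{f}$ is an eigenvalue of $M$
on the whole line. Each such line meets the locus $\alpha\beta=0$. There
the system is triangular, and the eigenvalues of $M$ are $e^{tm_{g}(\alpha+\lambda)}$
and $e^{tn_{g}(\beta+\lambda)}$. Hence $e^{f}=e^{tL}$ for a linear form
$L(\alpha,\beta,\lambda)$ with integer coefficients. By analytic continuation
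again, $e^{tL}$ is an eigenvalue of $M$ for all parameters.

Now take $(\alpha,\beta,\lambda)=(\frac{1}{2},\frac{1}{2},-\frac{1}{2})$.
The two residues are nilpotent, and their sum has eigenvalues $\pm\frac{1}{2}$.
So the monodromies along $\gamma_{0}$ and $\gamma_{1}$ are unipotent,
and their product has trace $-2$. Such a pair is conjugate to
\[
\begin{pmatrix}1 & 2\\
0 & 1
\end{pmatrix},\qquad\begin{pmatrix}1 & 0\\
-2 & 1
\end{pmatrix}.
\]
These matrices identify $\Gamma$ with the principal congruence subgroup
of level two in $PSL_{2}(\mathbb{Z})$, in which the elements of trace
$\pm2$ are exactly the peripheral ones. The image of $g$ has determinant
$1$ and the eigenvalue $e^{tL}=\pm1$, so $g$ is peripheral.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} (2)]
If $\ell$ is peripheral, then $\cS_{w}(\ell)\subset\Q t^{w}$. The inclusion
then fails for $w=\nu+3$, since $\zeta(3)\notin\Q t^{3}$.

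Suppose that $\ell$ is not peripheral. By Lemma \ref{lem:peripheral},
some positive power of $\ell$ is represented by $g\in\Gamma$ with
$KG_{g}\neq0$. Choose a monomial in $\alpha,\beta,\lambda$ that occurs
in the Taylor expansion of $KG_{g}$ at the origin, and let $\nu-3$
be its degree. The coefficient of this monomial in
\[
\sum_{h}c_{g,h}(e^{t\lambda})\,e^{t(m_{h}\alpha+n_{h}\beta)}\,h
\]
has the form $t^{\nu-3}\xi$ with $\xi\in\Q[\Gamma]$. By (\ref{eq:K}),
$\kappa(\xi)\neq0$.

Take the coefficient of the same monomial in (\ref{eq:twist}), and
expand both sides by (\ref{eq:tau}). The traces of words that are not
rotations of each other are linearly independent as functions on matrices
of all sizes. So we may compare the coefficients of $\tr B(A_{0},A_{1})$
for a word $B$ of length $w$. On the right we get a nonzero rational
multiple of $t^{\nu-3}J_{\xi}(B)$. On the left we get an element of
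$\cS_{w+\nu-3}(g)$, because the blocks of $\mathrm{C}_{\lambda}(A_{0}+\alpha,A_{1}+\beta)$
are linear forms in $A_{0},A_{1},\alpha,\beta,\lambda$ with integer coefficients.
With Lemma \ref{lem:power}, this gives
\[
t^{\nu-3}\cS_{w}(\xi)\subset\cS_{w+\nu-3}(g)\subset\cS_{w+\nu-3}(\ell).
\]
By Proposition \ref{prop:xi}, for $w\geq\nu$ we conclude that
\[
t^{\nu}\tZ_{w-\nu}=t^{\nu-3}\sum_{j=0}^{w-\nu}t^{j}\cS_{w-\nu+3-j}(\xi)\subset\sum_{j=0}^{w-\nu}t^{j}\cS_{w-j}(\ell).\qedhere
\]
\end{proof}

\end{document}
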